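\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title[The periodic Lorentz gas in a magnetic field]{Diffusion and Kinetic Limit for the Periodic Lorentz Gas in a Constant Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a charged particle in a planar lattice of hard discs of radius $r$, under a constant magnetic field which is not a small perturbation. We assume only that the Larmor diameter is not the length of a lattice vector and that the shorter lattice vectors span the plane. For all small $r$ we prove that the colliding trajectories form one ergodic component and converge, after rescaling, to a nondegenerate Brownian motion. As $r\to0$ at fixed field, the motion on the time scale $1/r$ converges to a Markov renewal process with heavy-tailed waiting times, and the diffusion matrix is asymptotic to $r$ times that of this process. The proofs combine entrance time statistics for circle rotations with a mixing estimate which is uniform in $r$.
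\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the transport of a charged particle through a periodic array of hard discs in a constant perpendicular magnetic field. The system is the classical model of an antidot lattice and has been studied numerically in detail \cite{FGK}, \cite{FSS}. Without a field it is ergodic \cite{Si}. It is diffusive if the horizon is finite \cite{BS} and superdiffusive if it is not \cite{SzV}. The finite horizon theory extends to fields which bend every free flight only slightly \cite{CELS}, \cite{Ch}. For stronger fields there are criteria for hyperbolicity \cite{Gu} and examples of stable periodic orbits \cite{BK}, \cite{Ko}. To our knowledge, no limit theorem has been proved for the periodic model once complete Larmor circles fit between the discs.

A related problem is the limit of small scatterers. At zero field this limit was found in \cite{CG}, \cite{MS}. Its extension to an external force, in particular to a constant magnetic field, is one of the open problems listed by Golse \cite{Go}. The known results with a magnetic field concern randomly placed discs \cite{BMHH}, \cite{NSS}, \cite{LT}.

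We solve both problems for a fixed non-resonant field and small discs.

Let $\LL\subset\R^2$ be a lattice, and place a disc of radius $r$ at each of its points. The particle has position $q(t)$ and unit velocity $v(t)$. It moves counterclockwise along circles of radius $R$ and is reflected elastically by the discs. Throughout the paper $\LL$ and $R$ are fixed and satisfy:
\begin{enumerate}
\item[(A1)] $2R\neq |m|$ for all $m\in\LL$;
\item[(A2)] the vectors $m\in\LL$ with $|m|<2R$ span $\R^2$.
\end{enumerate}
For $\LL=\Z^2$ this means that $4R^2$ exceeds $1$ and is not a sum of two integer squares. If (A1) holds and (A2) fails, then for small $r$ every trajectory stays in a strip. Condition (A1) excludes flights between discs along near-semicircles, which is the mechanism behind the stable orbits of \cite{Ko}.

Most initial conditions lie on circles which miss all discs, and these take no part in transport. Let $M_r$ be the rest of the phase space, taken modulo $\LL$, and let $\Prob_r$ be the normalized Liouville measure on $M_r$.

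\begin{theorem}\label{ergodic}
There exists $r_0=r_0(\LL,R)>0$ such that for $r<r_0$ the flow on $(M_r,\Prob_r)$ is ergodic.
\end{theorem}

\begin{theorem}\label{brownian}
For $r<r_0$, the process $T^{-1/2}(q(Tt)-q(0))$, $t\in[0,1]$, converges in distribution in $C([0,1],\R^2)$ under $\Prob_r$, as $T\to\infty$, to a Brownian motion with a positive definite covariance matrix $D_r$. Almost every trajectory returns infinitely often to each disc that it hits.
\end{theorem}

A colliding particle circles one disc many times before it meets another. We call a collision a \emph{hop} if the preceding collision was with a different disc. Let $t_1<t_2<\dots$ be the positive times of hops. Let $\Delta_i\in\LL$ be the vector from the centre of the old disc to the centre of the new one at time $t_i$. Then
\begin{equation}\label{position}
q(t)-q(0)=\sum_{t_i\le t}\Delta_i+O(1).
\end{equation}

\begin{theorem}\label{kinetic}
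There is a Markov renewal process $X$ on $\LL$, with stationary increments, which has the following properties.
\begin{enumerate}
\item For every $n$, the vector $(rt_i,\Delta_i)_{i\le n}$ converges in distribution under $\Prob_r$, as $r\to0$, to the first $n$ jump times and jumps of $X$.
\item For $T\geq1$, the probability that $X$ has no jump in $[0,T]$ lies between two positive multiples of $1/T$.
\item The mean number $\lambda$ of jumps per unit time is positive and finite. If no circle of radius $R$ contains three points of $\LL$, then
\[
\lambda=\frac{2}{\pi^2}\sum_{m\in\LL,\ 0<|m|<2R}\frac{1}{|m|\sqrt{4R^2-|m|^2}}.
\]
\end{enumerate}
\end{theorem}

The process $X$ is constructed from random affine lattices in Section \ref{limit}. By part (2), its waiting times are not the exponential ones of a Boltzmann description.

\begin{theorem}\label{matrix}
As $r\to0$, we have $D_r/r\to\lambda\Sigma_0$, where $\Sigma_0$ is the asymptotic covariance matrix per jump of $X$. The matrix $\Sigma_0$ is positive definite.
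\end{theorem}

We do not treat resonant fields, nor the different scaling in which $R$ grows like $1/r$, which is the one used for random discs in \cite{BMHH}, \cite{NSS}.

In Section \ref{reduction} we write the dynamics as a linked twist map in the sense of \cite{BE}, \cite{Pr}, so that a hop becomes the entrance of a circle rotation into a union of short arcs. In Section \ref{limit} we describe such entrances by lattice points in a strip, a method of Marklof \cite{Ma} developed further in \cite{BKMP}, \cite{DMS}. Section \ref{pairs} contains the main work, a mixing estimate with constants independent of $r$. It uses standard pairs \cite{CD}, homogeneity strips \cite{BSC}, a growth lemma with a fractional exponent as in \cite{CZ}, and a Lyapunov weight as in \cite{HM}. The theorems are deduced in the last two sections.

We always assume that $r$ is small. Constants, including those implied by $\ll$, $\asymp$ and $O(\cdot)$, depend only on $\LL$ and $R$ unless stated otherwise.

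\section{Reduction to Rotations of the Guiding Centre}\label{reduction}

\subsection{The hop map}

Identify $\R^2$ with $\mathbb C$. Between collisions the guiding centre $c=q+iRv$ is constant. The circle with centre $c$ meets the disc at $m$ if and only if $c$ lies in the annulus
\[
\aaa_m=\{c:\ R-r\le |c-m|\le R+r\}.
\]
The function $u(\rho)=(\rho^2+r^2-R^2)/(2r\rho)$ maps $[R-r,R+r]$ diffeomorphically onto $[-1,1]$. Its inverse is $R+ru+O(r^2)$ in every $C^n$ norm.

Suppose that the particle hits the point $m+re^{i\chi}$. The number $(c-m)e^{-i\chi}=r+iRve^{-i\chi}$ has imaginary part equal to $R$ times the normal velocity. The reflection therefore conjugates this number, changing its argument from $-\psi$ to $\psi\in[0,\pi]$. By the law of cosines, $\cos\psi=u(|c-m|)$. Hence \emph{a collision turns $c$ about $m$ through the angle $2\pi\alpha$, where $\alpha\in[0,1]$ and $\cos\pi\alpha=u(|c-m|)$.} Differentiating $c=m+re^{i\chi}+iRv$ in $\chi$ and $\arg v$ shows that the flux measure on collisions is $1/R$ times area in the $c$-plane.

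Let $J$ be the finite set of pairs $j=(m_j,p_j)$ with $m_j\in\LL\setminus\{0\}$ and $|p_j|=|p_j-m_j|=R$. Put
\[
a_j=\frac{\arg p_j}{2\pi}\in[0,1),\qquad e^{i\gamma_j}=\frac{p_j-m_j}{p_j},\qquad \bar j=(-m_j,\,p_j-m_j)\in J .
\]
By (A1), $\sin\gamma_j\ne0$. The part of $\aaa_0$ covered by other annuli is thus $\WW=\bigcup_{j\in J}W_j$, where the \emph{window} $W_j$ is the component of $\aaa_0\cap\aaa_{m_j}$ containing $p_j$. The coordinates
\[
x=u(|c-m_j|),\qquad y=u(|c|)
\]
identify $W_j$ with $[-1,1]^2$. By the inverse function theorem, on $W_j$ we have $\arg c/2\pi=a_j+r\theta_j(x,y)$, where
\begin{equation}\label{theta}
\theta_j=\theta_j^0+O(r)\ \text{ in } C^2,\qquad
\theta_j^0(x,y)=\frac{x-y\cos\gamma_j}{2\pi R\sin\gamma_j}.
\end{equation}
The area element is $r^2(|\sin\gamma_j|^{-1}+O(r))\,dx\,dy$, with the error in $C^1$. Fix a constant $H$ which bounds all $2|\theta_j|$ and $2|\theta_j^0|$.

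Two windows can overlap only if they have the same point $p_j$. Order $J$ linearly so that indices with a common point $p$ appear in the order in which a particle, leaving $0$ along the circle with centre $p$, passes the points $m_j$. We call $j$ \emph{leading} if it is the least index with the point $p_j$.

Suppose that the particle leaves the disc at $0$ with centre $c$. If $c\notin\WW$, it next hits the same disc. Otherwise it next hits the disc at $m_l$, where $l$ is the least index with $c\in W_l$.

At a hop, translate the disc being hit to $0$. The incoming centre lies in a window $W_j$ such that $m_j$ is the previous disc. We call $(j,x,y)$ the \emph{state} of the hop. Almost every point of $\WW$ corresponds to exactly one state, in which $j$ is the greatest index of a window containing the point. The \emph{hop map} $F$, which sends a state to the next one, is invertible and preserves the normalized area $\mu=\mu_r$ on $\WW$.

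To compute $F(j,x,y)$, write $y=\cos\pi\alpha$ and $\xi_l=a_j-a_l$. Consider the triples $w=(k,l,s)$, with integers $k\ge1$, $s$ and with $l\in J$, for which the equation
\begin{equation}\label{hop}
k\alpha+s+\xi_l=r\bigl(\theta_l(z,y)-\theta_j(x,y)\bigr)
\end{equation}
has a solution $z\in[-1,1]$. Order the triples lexicographically by $(k,l)$; these two entries determine $s$. The least triple is the \emph{label} of the state. The particle hits the disc at $0$ exactly $k$ times and then hops by $m_l$. The next state and the time $\tau$ until it is reached are
\begin{equation}\label{F}
F(j,x,y)=(\bar l,y,z),\qquad \tau=2\pi Rk+O(1+rk).
\end{equation}
These formulas define $F$ at every point of $J\times[-1,1]^2$ with $\alpha\notin\Q$. An irrational rotation enters $\WW$ in both time directions, so the flow on $(M_r,\Prob_r)$ is the special flow over $(F,\mu)$ with roof $\tau$.

We write $\sigma_i=F^i\sigma_0$ for an orbit and $w_i=(k_i,l_i,s_i)$ for the label of $\sigma_{i-1}$. Thus $\Delta_i=m_{l_i}$.

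\subsection{Entrance times}

Let $Q=\lceil 4R/r\rceil$. By \eqref{theta}, each window meets each circle $y=\mathrm{const}$ in an arc of length at least $1/Q$, the whole circle having length $1$. Cut $[0,1]$ at the Farey fractions of order $Q$ and at the mediants of neighbouring fractions. We call the resulting intervals \emph{Farey intervals}. Each has an endpoint $a/d$ in lowest terms with $d\le Q$, and has length between $1/(2dQ)$ and $1/(dQ)$. For $\alpha$ in such an interval put $\delta=|\alpha-a/d|$.

\begin{lemma}\label{entrance}
If $\delta>0$, every orbit of the rotation by $\alpha$ enters every closed arc of length at least $1/Q$ at a positive time not exceeding $k^*(\alpha)=4/(d\delta)$. For every interval $A\subset[0,1]$ and every $K>0$,
\begin{equation}\label{tail}
|\{\alpha\in A:\ k^*(\alpha)\ge K\}|\ll \frac{|A|/r+|\log r|}{K}.
\end{equation}
\end{lemma}

\begin{proof}
The first $d$ iterates leave gaps of length at most $1/d+d\delta\le 2/d$. Every $d$ further steps move each of these points by $d\delta\le 1/Q$ in a fixed direction, so none of them can jump over the arc. The arc is reached by time $2d+2/(d\delta)\le4/(d\delta)$. The left side of \eqref{tail} is at most $\sum_{d\le Q}(d|A|+3)\cdot 8/(dK)$.
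\end{proof}

\begin{lemma}\label{kac}
For integers $K\ge1/r$ we have $\int (k-K)_+\,d\mu\asymp 1/(r^2K)$. Moreover, $\int r\tau\,d\mu\to1/\lambda$ as $r\to 0$ for some $\lambda\in(0,\infty)$. If the points $p_j$ are distinct, $\lambda$ is given by the formula in Theorem \ref{kinetic}.
\end{lemma}

\begin{proof}
The function $k$ is the first return time to $\WW$ of the area preserving map of $\aaa_0$ which rotates each circle by its own $\alpha$. By Kac's tower decomposition, $\area(\WW)\int(k-K)_+\,d\mu$ is the area of the set of points of $\aaa_0$ whose iterates at times $0,\dots,K-1$ avoid $\WW$. Since $\area(\aaa_0)=4\pi Rr$ and $\area(\WW)\asymp r^2$, we must show that this set has relative area $\asymp1/(rK)$.

The upper bound follows from \eqref{tail}. For the lower bound, fix a small $\kappa>0$. Consider the intervals $|\alpha-a/d|\le\kappa/(dK)$ around the reduced fractions $a/d\in[1/3,2/3]$ with $d\le\kappa/r$. They are disjoint, and their total length is $\gg1/(rK)$. For such $\alpha$, the $K$ iterates of a point $\vartheta$ lie within $\kappa/d$ of $\vartheta+d^{-1}\Z$. They avoid $\WW$ except for a set of $\vartheta$ of measure $O(d(\kappa/d+r))=O(\kappa)$, which is at most $1/2$.

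Kac's formula also gives $\int k\,d\mu=4\pi Rr/\area(\WW)$. After magnification by $1/r$ the windows converge to parallelograms, so $r^{-2}\area(\WW)$ tends to a limit $a_*>0$. By \eqref{F}, the second assertion holds with $\lambda=a_*/(8\pi^2R^2)$. If the $p_j$ are distinct, then $a_*=4\sum_j|\sin\gamma_j|^{-1}$. Each $m$ with $0<|m|<2R$ occurs for two indices $j$, both with $|\sin\gamma_j|=|m|\sqrt{4R^2-|m|^2}/(2R^2)$. This gives the formula.
\end{proof}

\section{The Limiting Process}\label{limit}

\subsection{Random affine lattices}

Fix $j\in J$. Choose $N_0\ge1$ and real numbers $\omega_1,\dots,\omega_e$, with $e\ge1$ and $1,\omega_1,\dots,\omega_e$ linearly independent over $\Q$, such that
\[
\xi_l=\frac{b_l}{N_0}+\sum_{i=1}^e c_{li}\,\omega_i,\qquad b_l,c_{li}\in\Z\quad(l\in J).
\]
Let $G=SL(2,\R)\ltimes(\R^2)^e$, with row vectors and the product $(M,\mathbf v)(M',\mathbf v')=(MM',\mathbf vM'+\mathbf v')$. Let $\Gamma=\Gamma(N_0)\ltimes(\Z^2)^e$, where $\Gamma(N_0)$ is the principal congruence subgroup, and let $Y=\Gamma\backslash G$. A point $g=\Gamma(M,\mathbf v)$ of $Y$ determines the affine lattices
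\[
\Lambda^l(g)=\bigl(\Z^2+(0,b_l/N_0)\bigr)M+\sum_i c_{li}\mathbf v_i,\qquad l\in J.
\]
The right action of $SL(2,\R)$ on $Y$ preserves the Haar probability measure and acts linearly on these sets. Put
\[
g_*=\Gamma\bigl(1,((0,\omega_i))_{i\le e}\bigr),\qquad
g_r(\alpha)=g_*\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\begin{pmatrix}r&0\\0&r^{-1}\end{pmatrix}.
\]
Then
\begin{equation}\label{points}
\Lambda^l(g_r(\alpha))=\{(rk,\ r^{-1}(k\alpha+s+\xi_l)):\ k,s\in\Z\}.
\end{equation}

We use the following consequence of Ratner's theorem. It is due to Dettmann, Marklof and Str\"ombergsson \cite{DMS}, and is stated for subgroups of finite index, with column vectors, in \cite[Theorem 1.1]{SV}.

\begin{theorem}\label{equi}
If $\alpha$ has an absolutely continuous distribution, then the distribution of $g_r(\alpha)$ converges weakly, as $r\to0$, to the Haar probability measure on $Y$.
\end{theorem}

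\subsection{The transition kernel}

For $(x,y)\in[-1,1]^2$ consider the half-strips
\[
\Pi_l=\{(t,\ \theta_l^0(z,y)-\theta_j^0(x,y)):\ t>0,\ |z|\le1\},\qquad l\in J.
\]
Among the points of the sets $\Lambda^l(g)\cap\Pi_l$ take the one with the lexicographically least $(t,l)$. Let $\KK_j(x,y)$ be the distribution of its parameters $(t,l,z)$ when $g$ is Haar distributed.

\begin{proposition}\label{kernel}
The probability measure $\KK_j(x,y)$ is well defined and weakly continuous in $(x,y)$. Let $y$ have a fixed absolutely continuous distribution, and let continuous functions $\vphi_r:[-1,1]\to[-1,1]$ converge uniformly to $\vphi$ as $r\to0$. Then the vector $(y,rk,l,z)$ associated by \eqref{hop} with the state $(j,\vphi_r(y),y)$ converges in distribution. In the limit, the last three entries have conditional law $\KK_j(\vphi(y),y)$ given $y$.
\end{proposition}

\begin{proof}
If $a_l=a_{l'}$, then $\Lambda^l=\Lambda^{l'}$ on all of $Y$. Otherwise these sets are almost surely disjoint, because their relative shift is either uniformly distributed or a nonzero torsion point. In particular, almost surely only the sets with $a_l=a_j$ contain the origin, and they contain it for every $g$.

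For fixed $(x,y)$ the following also hold almost surely:
\begin{itemize}
\item the lattice $\Lambda^j$ has no nonzero horizontal vector, and hence meets the interior of $\Pi_j$;
\item no nonzero point of $\bigcup_l\Lambda^l$ lies on the line $t=0$ or on the boundary of one of the half-strips;
\item distinct points of $\bigcup_l\Lambda^l$ have distinct first coordinates.
\end{itemize}
Indeed, Haar measure is invariant under rotations, and for any $g$ only countably many rotations violate these conditions.

At such a point $g$ the triple $(t,l,z)$ exists. It varies continuously under small changes of $g,x,y$ and under $C^1$-small changes of the functions $\theta_l^0$. This proves the first assertion.

By \eqref{points}, the triple $(rk,l,z)$ is obtained from $g_r(\alpha)$ by the same rule, with $\theta_l$ in place of $\theta_l^0$. Theorem \ref{equi} applies to every absolutely continuous law, so $(\alpha,g_r(\alpha))$ converges in distribution to a pair of independent variables. The second assertion follows from \eqref{theta} and the extended continuous mapping theorem.
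\end{proof}

\begin{lemma}\label{open}
There is $t_*>0$ such that for every $l\in J$ some nonempty open set $\UU_l\subset Y$ has the following property. For $g\in\UU_l$, the set $\Lambda^l(g)$ has a point $P$ in $(t_*,2t_*)\times(-1,1)$, and the only points of $\bigcup_{l'}\Lambda^{l'}(g)$ in $[0,2t_*]\times[-3H-3,3H+3]$ are $P$ and the origin.

Consequently there is $\kappa_0>0$ such that, for all $(x,y)$ and all leading $l$,
\begin{equation}\label{minor}
\KK_j(x,y)\bigl(\R_{>0}\times\{l\}\times dz\bigr)\ge\kappa_0\,dz\quad\text{on }[-1,1].
\end{equation}
\end{lemma}

\begin{proof}
Let $t=3t_*/2$, and let $M\in SL(2,\R)$ send $(1,\xi_l)$ to $(t,0)$ and $(0,1)$ to $(0,1/t)$. The points of $\Lambda^{l'}(g_*M)$ are
\[
\bigl(kt,\ (s+\xi_{l'}-k\xi_l)/t\bigr),\qquad k,s\in\Z .
\]
Only $k=0$ and $k=1$ can give points in the box. If $t_*$ is small, these points are the origin, for $a_{l'}=a_j$, and $(t,0)$, for $a_{l'}=a_l$. We may therefore take a small neighbourhood of $g_*M$ as $\UU_l$.

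Let $g\in\UU_l$, and apply the shear $(t,\zeta)\mapsto(t,\zeta+\beta t)$ with $\beta$ uniform in $|\beta|\le(H+1)/t_*$. The second coordinate of $P$ becomes uniform on an interval of length at most $4H+4$ which contains $[-H,H]$. No other point with $0<t\le2t_*$ enters $|\zeta|\le H$. If $l$ is leading, then $P$ is selected with index $l$ whenever it lies in $\Pi_l$. Shears preserve Haar measure and $\UU_l$ has positive measure, so \eqref{minor} follows.
\end{proof}

\subsection{The definition of $X$}

Consider the Markov chain on $J\times[-1,1]^2$ which, from $(j,x,y)$, draws $(t,l,z)$ according to $\KK_j(x,y)$ and moves to $(\bar l,y,z)$. To this step we attach the waiting time $2\pi Rt$ and the jump $m_l$.

By \eqref{theta}, the measures $\mu_r$ on $J\times[-1,1]^2$ converge in total variation to a measure $\mu_0$. We shall see in Section \ref{kineticproof} that $\mu_0$ is stationary for the chain and that the mean waiting time is $1/\lambda$. The process $X$ is the time-stationary version of this Markov renewal process. Explicitly, start the chain from $\mu_0$, weight its law by $\lambda$ times the first waiting time, and place the origin of time uniformly in the first waiting interval.

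\section{Standard Pairs and Loss of Memory}\label{pairs}

\subsection{Notation and the mixing estimate}

\begin{definition}
A standard pair $\nu=(j,\vphi,I,f)$ consists of an index $j\in J$, a $C^2$ function $\vphi:[-1,1]\to[-1,1]$ with $|\vphi'|,|\vphi''|\le1$, an interval $I\subset[-1,1]$, and a probability density $f$ on $I$ with
\[
|\log f(y)-\log f(y')|\le|y-y'|^{1/2}.
\]
We identify $\nu$ with the law of $(j,\vphi(y),y)$ when $y$ has density $f$, and put $V(\nu)=|I|^{-1/4}$. The pair is called flat if $I=[-1,1]$ and $f=1/2$.
\end{definition}

Note that $f\asymp1/|I|$. The aim of this section is the following estimate.

\begin{proposition}\label{memory}
For all sufficiently small $r$, all standard pairs $\nu,\tilde\nu$ and all $n\geq 1$, the laws of $(w_i)_{i>n}$ under $\nu$ and $\tilde\nu$ are at total variation distance $O\bigl((V(\nu)+V(\tilde\nu))\,n^{-3}\bigr)$.
\end{proposition}

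We first describe the image of a standard pair. The variable $\alpha$ ranges over an interval $A\subset[0,1]$ and has density
\[
\varrho(\alpha)=\pi f(\cos\pi\alpha)\sin\pi\alpha .
\]
Since $\sin\pi\alpha$ is concave, its maximum on $A$ is at most twice its mean. Hence $\varrho\ll1/|A|\ll 1/|I|$. For $\alpha\in\R$ and $|z|\le1$ put
\[
h_l(\alpha,z)=\theta_l(z,\cos\pi\alpha)-\theta_j(\vphi(\cos\pi\alpha),\cos\pi\alpha).
\]
By \eqref{theta}, $h_l$ is bounded in $C^2$, with $|\partial_zh_l|\asymp1$ and $|\partial_z^2h_l|\ll r$. So for every triple $w=(k,l,s)$ and every $z\in[-1,1]$, the equation $k\alpha+s+\xi_l=rh_l(\alpha,z)$ has a unique real solution $\alpha_w(z)$. From $\alpha_w'=r\partial_zh_l/(k-r\partial_\alpha h_l)$ we get
\begin{equation}\label{branch}
|\alpha_w'|\asymp r/k,\qquad |\alpha_w''/\alpha_w'|\ll r .
\end{equation}
Put
\[
\vphi_w=\cos\pi\alpha_w,\qquad B_w=\alpha_w([-1,1]),\qquad Z_w=B_w\setminus\bigcup_{w'<w}B_{w'}.
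\]
The sets $Z_w$ are disjoint finite unions of intervals. The point of $\nu$ with parameter $\alpha=\alpha_w(z)\in Z_w$ has label $w$ and image $(\bar l,\vphi_w(z),z)$. By \eqref{branch}, $|\vphi_w'|,|\vphi_w''|\ll r$.

Cut $(0,1)$ into \emph{homogeneity strips} at the points $1/n$ and $1-1/n$, $n\ge2$. The strip containing $\alpha$ has length $\asymp\sin^2\pi\alpha$. Therefore $\log\sin\pi\alpha$ is $\frac12$-H\"older on each strip, with a uniform constant.

A \emph{piece} is a nondegenerate component $P$ of the intersection of some $A\cap Z_w$ with a homogeneity strip. Let $p_P$ be its probability and $k_P$ its value of $k$. The image of $\nu$ conditioned on $P$ is $\nu_P=(\bar l,\vphi_w,I_P,f_P)$, where $I_P=\alpha_w^{-1}(P)$ and $f_P$ is proportional to $\varrho(\alpha_w)|\alpha_w'|$. By \eqref{branch}, $\log f_P$ is $\frac12$-H\"older with constant $O(r^{1/2})$. Thus $\nu_P$ is a standard pair and $F_*\nu=\sum_Pp_P\nu_P$.

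If $I_P=[-1,1]$, then $f_P=\frac12+O(r^{1/2})$, and $2f_P-\frac12$ is also the density of a standard pair. In this case we split $\nu_P$ into two parts of equal weight, with densities $\frac12$ and $2f_P-\frac12$. The first part is flat.

These decompositions define a Markov chain $\nu=\nu_0,\nu_1,\dots$ of standard pairs. Its history up to time $n$ determines $w_1,\dots,w_n$, and conditionally on this history $\sigma_n$ has law $\nu_n$.

\subsection{The growth lemma}

\begin{lemma}\label{growth}
There is $C_1\ge1$ such that $\E V(\nu_1)\le\frac12V(\nu)+C_1$ for every standard pair $\nu$.
\end{lemma}

\begin{proof}
For an interval $A'\subset[0,1]$ let
\[
S(A')=\sum_P|P|^{3/4}(r/k_P)^{1/4},
\]
where $P$ runs over the components of all the sets $A'\cap Z_w$. This quantity is subadditive under partitions of $A'$ into intervals. We claim that
\begin{equation}\label{S}
S(A')\ll|A'|+r^{1/4}|\log r|\,|A'|^{3/4}.
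\end{equation}

Let $K$ be a power of $2$, and let $L_K$ be the total length of the components with $K\le k_P<2K$. Each of them begins at an endpoint of $A'$ or of some $B_w$ with $k<2K$. Their number is therefore $O(K^2|A'|+K)$. By H\"older's inequality they contribute
\begin{equation}\label{dyadic}
\ll L_K^{3/4}\,r^{1/4}\bigl(1+(K|A'|)^{1/4}\bigr).
\end{equation}

\emph{Case 1: $|A'|\ge r^3$.} Put $K_0=1/r+|\log r|/|A'|$. By \eqref{tail}, $L_K\ll|A'|\min(1,K_0/K)$. Summing \eqref{dyadic} over $K$ gives
\[
S(A')\ll r^{1/4}|A'|^{3/4}\bigl(\log K_0+(K_0|A'|)^{1/4}\bigr).
\]
Since $\log K_0\ll|\log r|$, this implies \eqref{S}.

\emph{Case 2: $|A'|<r^3$.} Now $A'$ meets at most two Farey intervals, so we may assume that it lies in one. We write $\alpha=a/d+\delta$; the case $\alpha=a/d-\delta$ is symmetric. Cut $A'$ into the intervals $A_i$ on which $2^{-i-1}<\delta\le2^{-i}$. Then $\sum_i|A_i|^{3/4}\ll|A'|^{3/4}$.

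We show that for $\alpha,\alpha'\in A_i$,
\begin{equation}\label{comparable}
k(\alpha)>d\quad\Longrightarrow\quad k(\alpha')\le4k(\alpha).
\end{equation}
Let $(k,l,s)$ be the label at $\alpha$, write $\alpha'=a/d+\delta'$, and put
\[
E(\alpha')=r\min_zh_l(\alpha',z)-\xi_l-s-ka/d .
\]
This function has Lipschitz constant $O(r)$. Windows have length at least $1/Q$. So if $k'\ge1$, $k'\equiv k \pmod d$ and $0\le k'\delta'-E(\alpha')\le1/Q$, then the orbit with parameter $\alpha'$ is in $W_l$ at time $k'$.

At $\alpha$, the orbit is in $W_l$ at time $k$ but not at time $k-d\ge1$. Hence
\[
\delta\le(k-d)\delta<E(\alpha)\le k\delta .
\]
Since $|\delta'-\delta|\le\delta$, it follows that $0<E(\alpha')\le(k+\frac12)\delta$. Let $k'$ be the least positive integer with $k'\equiv k\pmod d$ and $k'\delta'\ge E(\alpha')$. Then $k'\delta'-E(\alpha')\le d\delta'\le1/Q$, and $k'\le 2k+1+d\le4k$. This proves \eqref{comparable}.

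Since $d\le Q$, it follows from \eqref{comparable} that only $O(|\log r|)$ values of $K$ occur on $A_i$. By Lemma \ref{entrance}, each of them satisfies $K|A_i|\ll1$. Now \eqref{dyadic} gives $S(A_i)\ll r^{1/4}|\log r|\,|A_i|^{3/4}$, and summing over $i$ proves \eqref{S}.

For a piece $P$ we have $p_P\ll|P|/|A|$ and $|I_P|\asymp k_P|P|/r$. Apply \eqref{S} to the intersections $A'$ of $A$ with the homogeneity strips. We obtain
\[
\E V(\nu_1)\ll1+r^{1/4}|\log r|\;|A|^{-1}\sum_{A'}|A'|^{3/4}.
\]
Let $b=\max_A\sin\pi\alpha$. Then $|A|\le b$ and $|I|\le\pi b|A|$. All but at most two of the $A'$ are whole strips, so by concavity of $\sin\pi\alpha$,
\begin{align*}
|A|^{-1}\sum_{A'}|A'|^{3/4}&\ll|A|^{-1/4}+\frac1{|A|}\int_A(\sin\pi\alpha)^{-1/2}\,d\alpha\\
&\ll|A|^{-1/4}+b^{-1/2}\ll V(\nu).
\end{align*}
The lemma follows because $r^{1/4}|\log r|\to0$.
\end{proof}

By iteration,
\begin{equation}\label{iterate}
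\E V(\nu_n)\le2^{-n}V(\nu)+2C_1 .
\end{equation}

\subsection{Nearby curves}

\begin{lemma}\label{nearby}
Let $\nu=(j,\vphi,I,f)$ and $\tilde\nu=(j,\tilde\vphi,I,f)$ be standard pairs, and let $\eta=\|\vphi-\tilde\vphi\|_{C^1}$. Then $\|\vphi_w-\tilde\vphi_w\|_{C^1}\le C_2r\eta$ for every $w$, with a constant $C_2$. The laws of $(w_i)_{i\ge1}$ under $\nu$ and $\tilde\nu$ are at total variation distance $O(\eta^{1/8}V(\nu))$.
\end{lemma}

\begin{proof}
The equations for $\alpha_w$ and $\alpha_w'$ give
\begin{equation}\label{close}
|\alpha_w-\tilde\alpha_w|\ll r\eta/k,\qquad|\tilde\alpha_w'/\alpha_w'-1|\ll r\eta .
\end{equation}
This implies the first assertion.

Extend $\varrho$ by zero outside $A$. On the event $w_1=w$, the coordinate $z$ has the unnormalized density
\[
f_w(z)=\varrho(\alpha_w(z))\,|\alpha_w'(z)|\,\mathbf 1_{Z_w}(\alpha_w(z)).
\]
We claim that
\begin{equation}\label{L1}
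\sum_w\|f_w-\tilde f_w\|_{L^1}\ll\eta^{1/2}/|I| .
\end{equation}
Put $K=1/(r\eta^{1/2})$. By \eqref{tail}, the labels with $k>K$ contribute $O(\eta^{1/2}/|I|)$. Now let $k\le K$, and write $\alpha=\alpha_w(z)$ and $\tilde\alpha=\tilde\alpha_w(z)$.

Suppose that $\alpha\in Z_w$ and $\tilde\alpha\notin\tilde Z_w$. Then $\tilde\alpha\in\tilde B_{w'}$ and $\alpha\notin B_{w'}$ for some $w'$ with $k'\le k$. By \eqref{close}, $\alpha$ lies within $O(r\eta/k')$ of an endpoint of $B_{w'}$. For each $k'$ there are $O(k')$ relevant endpoints. Hence such $\alpha\in[0,1]$ form a set of measure $O(r\eta K)=O(\eta^{1/2})$, and they contribute $O(\eta^{1/2}/|I|)$. The case with the two curves exchanged is the same.

Suppose that $\alpha\in Z_w$ and $\tilde\alpha\in\tilde Z_w$. Then
\[
|f_w(z)-\tilde f_w(z)|\ll\bigl(|\varrho(\alpha)-\varrho(\tilde\alpha)|+\eta/|I|\bigr)\,|\alpha_w'(z)|,
\]
and the left side vanishes unless $\alpha$ is within $O(\eta)$ of $A$. The function $\varrho$ is $\frac12$-H\"older on $A$ with constant $O(1/|I|)$. So the bracket is $O(\eta^{1/2}/|I|)$, except within $O(\eta)$ of the endpoints of $A$, where it is $O(1/|I|)$. Integrating over the disjoint sets $Z_w$ proves \eqref{L1}.

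The left side of \eqref{L1} is also at most $2$, and is therefore $O(\eta^{1/8}V(\nu))$. At this cost we may replace $\tilde f_w$ by $f_w$ on the curves $\tilde\vphi_w$. Let $d_n$ denote the distance between the laws of the first $n$ labels. Then
\[
d_n(\nu,\tilde\nu)\le O(\eta^{1/8}V(\nu))+\sum_Pp_P\,d_{n-1}(\nu_P,\hat\nu_P),
\]
where $\hat\nu_P=(\bar l,\tilde\vphi_w,I_P,f_P)$. Iterating, and using the first assertion and \eqref{iterate}, we get
\[
d_n(\nu,\tilde\nu)\ll\sum_{i\ge0}\bigl((C_2r)^i\eta\bigr)^{1/8}\,\E V(\nu_i)\ll\eta^{1/8}V(\nu)
\]
uniformly in $n$.
\end{proof}

\subsection{Common labels}

Let $l_0$ be the least element of $J$, and let $j_0=\bar l_0$.

\begin{lemma}\label{common}
For every $\eps>0$ there is $\kappa>0$ such that the following holds for all $r$ small enough in terms of $\eps$. For every $j$ and every interval $I$ with $|I|\ge\eps$, there is a set of at least $\kappa r^{-2}$ triples $w=(k,l_0,s)$ such that, for every standard pair $(j,\vphi,I,f)$, each of the intervals $B_w$ is a piece of probability at least $\kappa r^2$.
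\end{lemma}

\begin{proof}
In this proof constants may depend on $\eps$. There is a finite family of intervals, each inside a homogeneity strip, such that every $A$ with $|A|\ge\eps/\pi$ contains a member $A'$ of the family. By Theorem \ref{equi}, the set of $\alpha$ in the middle third of $A'$ with $g_r(\alpha)\in\UU_{l_0}$ has measure $\gg1$.

For each such $\alpha$, Lemma \ref{open} and \eqref{points} give a triple $w=(k,l_0,s)$ with
\[
t_*<rk<2t_*,\qquad|k\alpha+s+\xi_{l_0}|<r .
\]
One triple accounts for a set of $\alpha$ of measure $O(r^2)$. We thus obtain $\gg r^{-2}$ triples, and they do not depend on $\vphi$ or $f$.

Every $\alpha'\in B_w$ satisfies $k|\alpha'-\alpha|\le(H+1)r$, so $B_w\subset A'$. Suppose that $\alpha'$ also lies in $B_{w'}$ with $w'<w$. Then $k'<k$, because $l_0$ is least, and $|k'\alpha+s'+\xi_{l'}|\le(2H+1)r$. This gives a further point in the box of Lemma \ref{open}, which is impossible. Hence $B_w=Z_w$ is a piece. Its probability is $\gg r^2$ by \eqref{branch}.
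\end{proof}

\subsection{The proof of Proposition \ref{memory}}

We couple the chains started from $\nu$ and $\tilde\nu$ in blocks of $N\geq1$ steps. Let $U$ be the sum of the two values of $V$ at the beginning of a block, and let $U'$ be this sum at its end. By \eqref{iterate}, $\E U'\le U/2+4C_1$ for any coupling.

If $U>16C_1$, run the chains independently and declare the block unsuccessful. If $U\le16C_1$, both intervals have length at least $\eps=(16C_1)^{-4}$. Lemma \ref{common} then provides $\kappa_1\in(0,1/2)$, independent of $r$, with two properties:
\begin{itemize}
\item with probability at least $\kappa_1$, both chains reach flat pairs with index $j_0$ in one step;
\item from two such flat pairs, a step can be coupled so that, with probability at least $\kappa_1$, both chains use the same label and again reach flat pairs with index $j_0$.
\end{itemize}
Call the block successful if all $N$ steps go in this way. This has probability at least $p=\kappa_1^N$. After a successful block, Lemma \ref{nearby} shows that the two curves are at $C^1$ distance $O((C_2r)^{N-1})$. By the same lemma, the conditional laws of all later labels are then at distance $O((C_2r)^{(N-1)/8})$.

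Put $\beta=p/(16C_1)$. We have
\begin{equation}\label{weight}
\E\bigl[(1+\beta U')\,\mathbf 1_{\text{block unsuccessful}}\bigr]\le(1-p/8)(1+\beta U).
\end{equation}
Indeed, if $U\le16C_1$, the left side is at most $1-3p/4+\beta U/2$. If $U>16C_1$, it is at most $1+3\beta U/4$, and $\beta U>p$.

By \eqref{weight}, the probability that none of the first $\lfloor n/N\rfloor$ blocks succeeds is at most $(1+V(\nu)+V(\tilde\nu))e^{-p\lfloor n/N\rfloor/8}$. Stopping at the first success, we see that the distance in the proposition is
\[
\ll(V(\nu)+V(\tilde\nu))\,e^{-p\lfloor n/N\rfloor/8}+(C_2r)^{(N-1)/8}.
\]
We may assume that $n$ is large. Take $N=\lfloor\log n/(2\log(1/\kappa_1))\rfloor$, so that $p\asymp n^{-1/2}$. The exponential is then $O(n^{-3})$. The last term is $O(n^{-3})$ as soon as $C_2r\le\kappa_1^{48}$. \qed

\subsection{The invariant measure}

In the square with index $j$, the measure $\mu$ is carried by the complement of the windows $W_{j'}$ with $j'>j$ and $p_{j'}=p_j$. By (A1), the circles of radius $R$ about $m_j$ and $m_{j'}$ cross transversally. Hence each of these windows meets a line $x=\mathrm{const}$ in an interval.

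Disintegrating along these lines, we write $\mu$ as a mixture of standard pairs with constant $\vphi$, at most $|J|$ on each line. The weight of a pair is $O(|I|)\,dx$, so the mean of $V$ is $O(1)$. For the chain started from this mixture, \eqref{iterate} gives
\begin{equation}\label{tight}
\sup_n\E V(\nu_n)\ll1 .
\end{equation}

Averaging over $\tilde\nu$ in Proposition \ref{memory} shows that the laws of $(w_i)_{i>n}$ under a standard pair $\nu$ and under $\mu$ differ by $O(V(\nu)n^{-3})$. Apply this to the pair reached after any number of steps, and use \eqref{tight} and stationarity. We obtain, uniformly in $r$,
\begin{equation}\label{mixing}
|\mu(\mathcal E\cap\mathcal E')-\mu(\mathcal E)\mu(\mathcal E')|\ll n^{-3}
\end{equation}
whenever $\mathcal E$ depends on $(w_i)_{i\le0}$ and $\mathcal E'$ depends on $(w_i)_{i>n}$.

\section{Proof of Theorem \ref{kinetic}}\label{kineticproof}

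Let $\eps>0$, and let $\Phi(x,y,t,l,z)$ be bounded and continuous. We first note that, as $r\to0$,
\begin{equation}\label{onestep}
\int\Phi(x,y,rk,l,z)\,d\nu-\int\Bigl(\int\Phi(x,y,\cdot)\,d\KK_j(x,y)\Bigr)d\nu\longrightarrow0
\end{equation}
uniformly over standard pairs with $|I|\ge\eps$. Indeed, any sequence of such pairs has a subsequence along which $j$ is constant, $\vphi$ converges uniformly and $f\mathbf 1_I$ converges in $L^1$. Along this subsequence \eqref{onestep} follows from Proposition \ref{kernel}.

We now prove by induction on $n$ that, under $\mu$, the vector
\[
(\sigma_0,\dots,\sigma_n;\ rk_1,\dots,rk_n)
\]
converges in distribution to the corresponding vector for the Markov chain of Section \ref{limit} started from $\mu_0$. For $n=0$ this is the convergence $\mu_r\to\mu_0$.

For $n\geq1$ it suffices to test against products of bounded Lipschitz functions of the single entries. Condition on the first $n-1$ steps of the chain of standard pairs. This fixes $k_1,\dots,k_{n-1}$. It also fixes $\sigma_0,\dots,\sigma_{n-2}$ up to $O(r)$, since pieces have length $O(r)$. The state $\sigma_{n-1}$ has law $\nu_{n-1}$. By \eqref{tight}, the interval of $\nu_{n-1}$ is shorter than $\eps$ with probability $O(\eps^{1/4})$.

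By \eqref{onestep}, we may therefore replace the factors depending on $\sigma_n$ and $rk_n$ by their integral against the kernel at $\sigma_{n-1}$. The error is $o(1)+O(\eps^{1/4})$. This integral is a continuous function of $\sigma_{n-1}$, so the induction hypothesis applies. Letting $\eps\to0$ completes the induction. In particular, $\mu_0$ is stationary.

By Lemma \ref{kac} and \eqref{F}, the variables $r\tau$ are uniformly integrable and $r\tau-2\pi R\,rk\to0$ in $L^1(\mu)$. Hence the limiting waiting time $2\pi Rt$ has mean $1/\lambda$, which gives part (3).

Under $\Prob_r$, the state of the last hop before time $0$ has law $\tau\mu/\int\tau\,d\mu$, and $t_1$ is conditionally uniform in $[0,\tau]$. Uniform integrability allows us to pass to the limit with this weight, and we obtain part (1).

Finally, the probability that $X$ has no jump in $[0,T]$ equals
\[
\lambda\,\E(2\pi Rt-T)_+=\lambda\lim_{r\to0}\int(2\pi R\,rk-T)_+\,d\mu .
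\]
This is $\asymp1/T$ by Lemma \ref{kac}, which proves part (2). \qed

\section{Proofs of Theorems \ref{ergodic}, \ref{brownian} and \ref{matrix}}

\begin{proof}[Proof of Theorem \ref{ergodic}]
Suppose that two bi-infinite orbits of $F$ have the same labels. Their states have the form $(j_i,\cos\pi\alpha_{i-1},\cos\pi\alpha_i)$ and $(j_i,\cos\pi\tilde\alpha_{i-1},\cos\pi\tilde\alpha_i)$. Subtracting the equations \eqref{hop} gives
\[
\sup_i|\alpha_i-\tilde\alpha_i|\ll r\sup_i|\alpha_i-\tilde\alpha_i|,
\]
so the orbits coincide. Thus $(F,\mu)$ is isomorphic to the shift on label sequences, which is mixing by \eqref{mixing}. A special flow over an ergodic map is ergodic.
\end{proof}

The symmetry $(q,v)\mapsto(-q,-v)$ preserves the dynamics and reverses all hop vectors. Hence $\int\Delta_i\,d\mu=0$. The $\Delta_i$ are bounded, so by \eqref{mixing} the series
\[
\Sigma_r=\sum_{i\in\Z}\int\Delta_0\otimes\Delta_i\,d\mu
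\]
converges uniformly in $r$. By Section \ref{kineticproof}, each term has a limit as $r\to0$. Therefore $\Sigma_r\to\Sigma_0$, where $\Sigma_0$ is given by the same series for the limiting stationary chain.

\begin{lemma}\label{positive}
The matrix $\Sigma_0$ is positive definite.
\end{lemma}

\begin{proof}
Let $\KK$ be the transition operator of the limiting chain, whose states we again denote by $\sigma_i$. Let $l$ be leading. By \eqref{minor}, the two-step transition probability from any state dominates $\kappa_0^2\,dx\,dy$ on the square with index $\bar l$. Hence the chain is uniformly ergodic, and $\mu_0$ dominates the same measure.

Suppose that $\mathbf e\cdot\Sigma_0\mathbf e=0$ for some $\mathbf e\ne0$. Put $\Psi(j,x,y)=-\mathbf e\cdot m_j$, so that $\Psi(\sigma_i)=\mathbf e\cdot\Delta_i$. This function has mean zero, so $\Xi=\sum_{i\ge1}\KK^i\Psi$ is bounded. The variables $\Psi(\sigma_i)+\Xi(\sigma_i)-\Xi(\sigma_{i-1})$ are stationary martingale differences with variance $\mathbf e\cdot\Sigma_0\mathbf e$, and so they vanish. By \eqref{minor}, for every leading $l$ and almost all $(x,y,z)\in[-1,1]^3$,
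\[
\mathbf e\cdot m_l+\Xi(\bar l,y,z)-\Xi(\bar l,x,y)=0 .
\]
Integrating over the cube gives $\mathbf e\cdot m_l=0$.

Now let $m$ be a shortest vector of $\LL$ with $\mathbf e\cdot m\ne0$. By (A2), $|m|<2R$. Choose the circle of radius $R$, with centre $p$, on which the counterclockwise arc from $0$ to $m$ is less than a semicircle. If a lattice point $m'$ lay inside this arc, both $m'$ and $m-m'$ would be shorter than $m$, which would force $\mathbf e\cdot m=0$. Hence $(m,p)$ is leading, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{brownian} and \ref{matrix}]
By Lemma \ref{positive}, $\Sigma_r$ is positive definite for small $r$.

A bounded, centred, stationary real sequence with summable strong mixing coefficients satisfies the functional central limit theorem \cite{DMR}. Apply this to every projection of $(\Delta_i)$. It shows that the processes $n^{-1/2}\sum_{i\le nt}\Delta_i$, linearly interpolated, are tight and that the increments of any limit are Gaussian. By \eqref{mixing} these increments are independent. So under $\mu$ the processes converge to a Brownian motion with covariance $\Sigma_r$.

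For an ergodic map, such convergence persists under every absolutely continuous initial law \cite{Z}. In particular it holds under $\tau\mu/\int\tau\,d\mu$. By the ergodic theorem, the number of hops up to time $T$ is almost surely asymptotic to $T/\int\tau\,d\mu$. A random change of time and \eqref{position} now give the convergence in Theorem \ref{brownian}, with
\[
D_r=\frac{\Sigma_r}{\int\tau\,d\mu}.
\]
By Lemma \ref{kac}, $D_r/r\to\lambda\Sigma_0$. This proves Theorem \ref{matrix}.

Finally, a $\Z^2$-valued cocycle over an ergodic probability preserving map is recurrent if its sums, divided by $\sqrt n$, converge to a centred Gaussian law \cite{Co}, \cite{Sch}. Hence $\Delta_1+\dots+\Delta_n=0$ for infinitely many $n$, almost surely. The same holds starting from any hop, and this is the last assertion of Theorem \ref{brownian}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKMP} Bachurin, P., Khanin, K., Marklof, J., Plakhov, A., {\it Perfect retroreflectors and billiard dynamics}, J. Mod. Dyn. {\bf 5} (2011), pp. 33--48.

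\bibitem{BK} Berglund, N., Kunz, H., {\it Integrability and ergodicity of classical billiards in a magnetic field}, J. Stat. Phys. {\bf 83} (1996), pp. 81--126.

\bibitem{BMHH} Bobylev, A.V., Maa\o, F.A., Hansen, A., Hauge, E.H., {\it Two-dimensional magnetotransport according to the classical Lorentz model}, Phys. Rev. Lett. {\bf 75} (1995), pp. 197--200.

\bibitem{BS} Bunimovich, L.A., Sinai, Ya.G., {\it Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. {\bf 78} (1981), pp. 479--497.

\bibitem{BSC} Bunimovich, L.A., Sinai, Ya.G., Chernov, N.I., {\it Statistical properties of two-dimensional hyperbolic billiards}, Russian Math. Surveys {\bf 46} (1991), no. 4, pp. 47--106.

\bibitem{BE} Burton, R., Easton, R.W., {\it Ergodicity of linked twist maps}, in: Lecture Notes in Math. {\bf 819}, Springer, 1980, pp. 35--49.

\bibitem{CG} Caglioti, E., Golse, F., {\it On the Boltzmann--Grad limit for the two dimensional periodic Lorentz gas}, J. Stat. Phys. {\bf 141} (2010), pp. 264--317.

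\bibitem{Ch} Chernov, N., {\it Sinai billiards under small external forces}, Ann. Henri Poincar\'e {\bf 2} (2001), pp. 197--236.

\bibitem{CD} Chernov, N., Dolgopyat, D., {\it Brownian Brownian motion I}, Mem. Amer. Math. Soc. {\bf 198} (2009), no. 927.

\bibitem{CELS} Chernov, N., Eyink, G., Lebowitz, J., Sinai, Ya., {\it Steady-state electrical conduction in the periodic Lorentz gas}, Comm. Math. Phys. {\bf 154} (1993), pp. 569--601.

\bibitem{CZ} Chernov, N., Zhang, H.-K., {\it On statistical properties of hyperbolic systems with singularities}, J. Stat. Phys. {\bf 136} (2009), pp. 615--642.

\bibitem{Co} Conze, J.-P., {\it Sur un crit\`ere de r\'ecurrence en dimension 2 pour les marches stationnaires, applications}, Ergodic Theory Dynam. Systems {\bf 19} (1999), pp. 1233--1245.

\bibitem{DMS} Dettmann, C.P., Marklof, J., Str\"ombergsson, A., {\it Universal hitting time statistics for integrable flows}, J. Stat. Phys. {\bf 166} (2017), pp. 714--749.

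\bibitem{DMR} Doukhan, P., Massart, P., Rio, E., {\it The functional central limit theorem for strongly mixing processes}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 30} (1994), pp. 63--82.

\bibitem{FGK} Fleischmann, R., Geisel, T., Ketzmerick, R., {\it Magnetoresistance due to chaos and nonlinear resonances in lateral surface superlattices}, Phys. Rev. Lett. {\bf 68} (1992), pp. 1367--1370.

\bibitem{FSS} Flie\ss er, M., Schmidt, G.J.O., Spohn, H., {\it Magnetotransport of the Sinai billiard}, Phys. Rev. E {\bf 53} (1996), p. 5690.

\bibitem{Go} Golse, F., {\it Recent results on the periodic Lorentz gas}, arXiv:0906.0191.

\bibitem{Gu} Gutkin, B., {\it Hyperbolic magnetic billiards on surfaces of constant curvature}, Comm. Math. Phys. {\bf 217} (2001), pp. 33--53.

\bibitem{HM} Hairer, M., Mattingly, J.C., {\it Yet another look at Harris' ergodic theorem for Markov chains}, in: Progr. Probab. {\bf 63}, Birkh\"auser, 2011, pp. 109--117.

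\bibitem{Ko} Kov\'acs, Z., {\it Orbit stability in billiards in magnetic field}, Phys. Rep. {\bf 290} (1997), pp. 49--66.

\bibitem{LT} Lutsko, C., T\'oth, B., {\it Diffusion of the random Lorentz process in a magnetic field}, arXiv:2411.03984.

\bibitem{Ma} Marklof, J., {\it The $n$-point correlations between values of a linear form}, Ergodic Theory Dynam. Systems {\bf 20} (2000), pp. 1127--1172.

\bibitem{MS} Marklof, J., Str\"ombergsson, A., {\it The Boltzmann--Grad limit of the periodic Lorentz gas}, Ann. of Math. {\bf 174} (2011), pp. 225--298.

\bibitem{NSS} Nota, A., Saffirio, C., Simonella, S., {\it Two-dimensional Lorentz process for magnetotransport: Boltzmann--Grad limit}, arXiv:1910.12983.

\bibitem{Pr} Przytycki, F., {\it Ergodicity of toral linked twist mappings}, Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983), pp. 345--354.

\bibitem{Sch} Schmidt, K., {\it On joint recurrence}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 327} (1998), pp. 837--842.

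\bibitem{Si} Sinai, Ya.G., {\it Dynamical systems with elastic reflections}, Russian Math. Surveys {\bf 25} (1970), no. 2, pp. 137--189.

\bibitem{SV} Str\"ombergsson, A., Vishe, P., {\it An effective equidistribution result for $SL(2,\R)\ltimes(\R^2)^{\oplus k}$ and application to inhomogeneous quadratic forms}, J. London Math. Soc. {\bf 102} (2020), pp. 143--204; arXiv:1811.10340.

\bibitem{SzV} Sz\'asz, D., Varj\'u, T., {\it Limit laws and recurrence for the planar Lorentz process with infinite horizon}, J. Stat. Phys. {\bf 129} (2007), pp. 59--80.

\bibitem{Z} Zweim\"uller, R., {\it Mixing limit theorems for ergodic transformations}, J. Theoret. Probab. {\bf 20} (2007), pp. 1059--1071.

\end{thebibliography}

\end{document}
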